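\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Real}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Kb}{\mathring K}
\newcommand{\Cuts}{\mathbb S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Cone}{\mathcal C^1}
\newcommand{\Gr}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathfrak G}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\de}{\,\mathrm d}
\DeclareMathOperator{\st}{st}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\title{Hausdorff measure at infinitesimal scales\\ and a paradoxical o-minimal field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every o-minimal field we define a Hausdorff measure which is nonzero on all definable sets of the right dimension, and which gives the volume of a box up to an infinitesimal relative error. It satisfies the co-area and Cauchy-Crofton formulae, without boundedness or Lipschitz assumptions. This precision cannot be improved in general: we construct an o-minimal field in which every infinitesimal enlargement of the unit square has an area-preserving embedding into the unit square. In the same field, a bounded set with interior splits into two copies of itself. This answers a question of Hrushovski, Peterzil and Pillay in the negative.
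\end{abstract}

\section{Introduction}
Fix an o-minimal expansion $K$ of a real closed field. Building on the measure of Berarducci and Otero~\cite{bo}, Fornasiero and Vasquez Rifo~\cite{fv} gave a real-valued Hausdorff measure to the definable sets of finite diameter. They proved the Cauchy-Crofton formula for it, and the co-area formula for Lipschitz maps. Their measure sees only one scale: a box with an infinitesimal side is null. We define a finitely additive measure $\Haus^e$ on all definable sets of dimension at most $e$, with values in a semiring of cuts of $K$ (\S\ref{sec:measure}). Its standard part is the measure of~\cite{fv}, it vanishes only in dimension less than $e$, and two boxes have the same measure exactly when the ratio of their volumes is infinitely close to~$1$. Both formulae hold for arbitrary definable sets, maps and nonnegative weights (\S\ref{sec:formulae}).

The closest earlier construction is that of Ma\v r\'ikov\'a and Shiota~\cite{ms}, extended to lower dimensions in~\cite{mw}. It is positive on small open sets, but it does not distinguish an infinitesimal volume $\epsilon$ from $2\epsilon$. Kaiser~\cite{kaiser} obtained an exact measure, with values in an ordered ring, for semialgebraic sets over fields with archimedean value group.

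One would like an exact measure in every o-minimal field. A weaker request was made by Hrushovski, Peterzil and Pillay (\cite[\S5]{hpp}; we follow the formulation in \cite[\S1]{ms}). For definable $X,Y\subseteq K^n$, write $X\cong Y$ if, after removing sets of dimension less than $n$, there is a definable $\Cone$ diffeomorphism between them with Jacobian determinant $\pm1$. Given a bounded $X$ of dimension $n$, they ask for a finitely additive, $\cong$-invariant measure $\mu$ on the bounded definable sets, with values in the real interval $[0,\infty]$, such that
\begin{equation}\label{eq:hpp}
0<\mu(X)<\infty .
\end{equation}
Such a $\mu$ exists if $X$ consists of finite points and its standard part has interior~\cite{marikova}. It also exists if $K$ satisfies every sentence true in all expansions of the real field~\cite{ms}, which not all o-minimal fields do~\cite{hp}. We show that in general it does not exist, for any $n\geq2$. In our example no monotone $\cong$-invariant separates more boxes than $\Haus^n$ does (Theorem~\ref{thm:paradox} and Corollary~\ref{cor:optimal}).

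The example is a field of transseries which defines a diffeomorphism of a circle that doubles a positive $1$-form (\S\ref{sec:paradox}). The form is the formal derivative of the first hyperlogarithm (see~\cite{dhk}). Most of the work goes into o-minimality. We adapt the Weierstrass theory of Cluckers, Lipshitz and Robinson~\cite{clr} to an ultrapower (\S\ref{sec:analytic}), and then extend isomorphisms by the method of van den Dries, Macintyre and Marker~\cite{dmm} (\S\ref{sec:omin}).

\section{Hausdorff measure at every scale}\label{sec:measure}
In this section and the next, $K$ is $(|L|+\aleph_0)^+$-saturated, where $L$ is its language. Sets definable in an arbitrary o-minimal field are measured in such an elementary extension. We write $\Kb$ for the ring of finite elements, $\st$ for the standard part, and $\Leb$ for the measure of~\cite{bo}. Thus $\Leb$ is additive on the definable subsets of $\Kb^n$ and vanishes in dimension less than $n$, and $\Leb(U)$ is the supremum of the volumes of finite disjoint unions of closed rational boxes inside~$U$.

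\begin{lem}\label{lem:derivative}
Let $U\subseteq[0,1]^n$ and $f:U\to\Kb^m$ be definable, and let $\delta>0$ be real. There are finitely many disjoint rational boxes in $U$, of total volume greater than $\Leb(U)-\delta$, on which $f$ is $\Cone$ and $|Df|$ is bounded by an integer.
\end{lem}
\begin{proof}
We may assume that $U$ is open and $f$ is $\Cone$. The set $\{|\partial_if_j|>N\}$ meets each line in the $i$-th direction in a number of intervals bounded independently of the line and of $N$. Each has length at most $2\sup|f|/N$. So the measure of this set tends to $0$ as the integer $N$ grows.
\end{proof}

\begin{dfn}
For $c\in K_{\geq0}$, let $[c]$ be the set of $t\in K_{\geq0}$ such that $t\leq qc$ for some rational $q\in(0,1)$. Let $\Cuts$ be the set of nonempty unions of sets $[c]$, ordered by inclusion, with elementwise sum and product. For $C\in\Cuts$ put $\st C:=\sup_{c\in C}\st c\in[0,\infty]$.
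\end{dfn}

Then $\Cuts$ is a linearly ordered semiring whose operations commute with suprema, and $c\mapsto[c]$ is a homomorphism. For $c,d>0$ we have $[c]=[d]$ if and only if $\st(c/d)=1$; in particular $[r]$ makes sense for real $r>0$. We often use that $C\leq C'$ as soon as $[q]C\leq C'$ for all rational $q\in(0,1)$.

For a definable map $f$ on a set of dimension $e$, we write $J_mf$ for its $m$-dimensional Jacobian along that set~\cite{morgan}. It is defined outside a set of dimension less than~$e$.

\begin{dfn}
Let $A\subseteq K^n$ and $g:A\to K_{\geq0}$ be definable, with $\dim A\leq e$ and $e\geq1$. For $c\in K_{>0}$, a \emph{$c$-chart} for $g$ is a definable injective $\Cone$ map $\varphi$ from a dense open subset of $(0,1)^e$ into $A$, such that $(g\circ\varphi)J_e\varphi\geq c$. Put
\[
\int_Ag\de\Haus^e:=\sup\{[c]: g\text{ has a $c$-chart}\},\qquad \Haus^e(A):=\int_A1\de\Haus^e,
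\]
where $\sup\emptyset=[0]$. For $e=0$ the integral is $[\sum_{x\in A}g(x)]$. The integral of a function $G:A\to\Cuts$ is the supremum of the integrals of the definable $h\geq0$ with $[h]\leq G$.
\end{dfn}

\begin{thm}\label{thm:measure}
Let $A$ and $g$ be as above.
\begin{enumerate}
\item The integral is additive in $A$, additive and monotone in $g$, and $\int cg=[c]\int g$ for $c\in K_{\geq0}$.
\item $\Haus^e(A)\neq[0]$ if and only if $\dim A=e$.
\item If $f:A'\to A$ is a definable bijection, then $\int_Ag\de\Haus^e=\int_{A'}(g\circ f)J_ef\de\Haus^e$.
\item If $A\subseteq\Kb^n$ and $g$ is finite, then $\st\int_Ag\de\Haus^e$ is the integral of $\st g$ against the Hausdorff measure of~\cite{fv}.
\item A box in $K^e$ of volume $c$ has measure $[c]$. If $A$ is bounded, then $\Haus^e(A)\leq[c]$ for some $c\in K$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Monotonicity and homogeneity are clear. Let $A=A_1\sqcup A_2$. Given $c_i$-charts into $A_i$, cut the cube into two slabs of volumes $c_i/(c_1+c_2)$ and rescale the charts to these slabs. This gives a $(c_1+c_2)$-chart into $A$. Conversely, let $\varphi$ be a $c$-chart into $A$. The sets $\varphi^{-1}(A_i)$ contain disjoint rational boxes of total volume as close to $1$ as we like, and a box of volume $v$ gives a $vc$-chart. This proves additivity in $A$.

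For additivity in the integrand, partition $\{g+h>0\}$ into sets on which $g/(g+h)$ varies by at most $1/N$. On each of them, $\int g+\int h$ lies between $[1-1/N]\int(g+h)$ and $[1+1/N]\int(g+h)$.

(2) A chart forces $\dim A=e$. If $\dim A=e$, some closed box has an injective $\Cone$ immersion into $A$, and its Jacobian has a positive minimum.

(3) By the chain rule, composition with $f$ and with $f^{-1}$ exchanges the $c$-charts of the two sides, after their domains are shrunk by sets of lower dimension.

(4) First let $n=e$ and $g=1$. Boxes inside $A$ give $\st\Haus^e(A)\geq\Leb(A)$. Conversely, let $\varphi$ be a $c$-chart with $c$ rational. Apply Lemma~\ref{lem:derivative} to $\varphi$ and then to $D\varphi$. We get boxes of total volume greater than $1-\delta$ on which $D\varphi$, $D^2\varphi$ and, since $|\det D\varphi|\geq c$, also $(D\varphi)^{-1}$ are bounded by an integer. After a finite subdivision $\varphi$ is bi-Lipschitz on each box, with finite constants. For such maps $\Leb$ satisfies the change of variables formula \cite[Lemma~2.9]{fv}, so $\Leb(A)\geq(1-\delta)c$.

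Approximation by step functions now gives (4) for $n=e$. In general, the measure of~\cite{fv} is obtained by cutting $A$, up to lower dimension, into pieces $F(U)$ with $U\subseteq\Kb^e$ and $F$ injective with finite derivative, and adding the numbers $\int_UJ_eF\de\Leb$. So (4) follows from (1) and (3).

(5) Rescale, and use (3) and (4).
\end{proof}

\begin{rem}\label{rem:dichotomy}
If $\Haus^n(X)=[t]$ with $t>0$, then $\mu(Y):=\st\int_Yt^{-1}\de\Haus^n$ is an invariant measure satisfying~\eqref{eq:hpp}. Every $C\in\Cuts$ not of the form $[t]$ satisfies $C+C=C$: indeed, if $t\in C$ and $2t\notin C$, then $C=[r][t]$ for a real $r\in[1,2]$.
\end{rem}

\section{Co-area and Cauchy-Crofton formulae}\label{sec:formulae}

\begin{thm}[Co-area Formula]\label{thm:coarea}
Let $A\subseteq K^n$, $f:A\to K^m$ and $g:A\to K_{\geq0}$ be definable, with $\dim A\leq e$ and $1\leq m\leq e$. Then
\[
\int_Ag\,J_mf\de\Haus^e=\int_{K^m}\Bigl(\int_{f^{-1}(y)}g\de\Haus^{e-m}\Bigr)\de\Haus^m(y).
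\]
\end{thm}

The points $y$ whose fibre has dimension greater than $e-m$ form a set of dimension less than $m$, and are disregarded. We begin with the case of a coordinate projection.

\begin{lem}[Fubini's theorem]\label{lem:fubini}
Let $g:K^m\times K^n\to K_{\geq0}$ be definable, and put $G(x):=\int g(x,y)\de\Haus^n(y)$. Then $\int g\de\Haus^{m+n}=\int G\de\Haus^m$.
\end{lem}
\begin{proof}
We may assume $m,n\geq1$. Let $h$ be definable with $[h]\leq G$, and let $q\in(0,1)$ be rational. Whenever $h(x)>0$, the function $g(x,\cdot)$ has a $qh(x)$-chart $\varphi_x$. By saturation and definable choice, the $\varphi_x$ can be taken in one definable family. If $\chi$ is a $c$-chart for $h$, then $(u,w)\mapsto(\chi(u),\varphi_{\chi(u)}(w))$ restricts to a $qc$-chart for $g$. Hence $\int G\leq\int g$.

Conversely, let $\varphi$ be a $c$-chart for $g$, let $f$ consist of its first $m$ coordinates, and fix a small rational $\delta>0$. The rank of $Df$ is $m$. Up to lower dimension, we can partition the cube into finitely many definable open sets $O$, on each of which $\varphi$ is $\mathcal C^2$ and the coordinates split as $(u,w)\in K^m\times K^n$ so that $|\det\partial_uf|$ is largest among the maximal minors. The map $\Theta(u,w):=(f(u,w),w)$ is a local diffeomorphism, so it has finite fibres. After refining the partition, it is injective on each $O$.

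By Cramer's rule, the entries of $\alpha:=-(\partial_uf)^{-1}\partial_wf$ lie in $[-1,1]$. By Lemma~\ref{lem:derivative}, after discarding measure less than $\delta$, each $O$ is an open rational box on which $|D\alpha|$ is bounded by an integer. Write $\Theta^{-1}(x,w)=(\xi(x,w),w)$ and $j:=|\det\partial_x\xi|$. Then $\partial_w\xi=\alpha(\xi,w)$, and differentiating in $x$ gives $|\partial_wj|\leq Nj$ for an integer~$N$.

Cut $[0,1]^n$ into closed cubes $B$ with rational side $\eta$ and centres $w_B$. For each pair $(O,B)$ put
\[
X_{O,B}:=\{x:\{x\}\times B\subseteq\Theta(O)\},\qquad Z_{O,B}:=\xi(X_{O,B},w_B).
\]
For small $\eta$, the mean value theorem gives $|j(x,w)/j(x,w_B)-1|\leq\delta$ on $X_{O,B}\times B$. Moreover, the sets $\Theta^{-1}(X_{O,B}\times B)$ cover all points of $O$ farther than a fixed multiple of $\eta$ from its boundary. Indeed, start at such a point and let $w$ run along a segment in $B$. Then $\Theta^{-1}(x,w)$ moves with bounded speed, so it stays in a closed box inside $O$ and is defined up to the end of the segment.

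The map $(\xi(x,w_B),w)\mapsto(\xi(x,w),w)$ sends $Z_{O,B}\times B$ onto $\Theta^{-1}(X_{O,B}\times B)$, with Jacobian at most $1+\delta$. So for small $\eta$, Theorem~\ref{thm:measure} gives
\[
(1+\delta)\sum_{O,B}\eta^n\Leb(Z_{O,B})\geq1-2\delta .
\]
Let $h_{O,B}(x):=(1-\delta)c\eta^nj(x,w_B)$ on $X_{O,B}$, and $0$ elsewhere. We have $\varphi\Theta^{-1}(x,w)=(x,y(x,w))$, with $g(x,y)|\det\partial_wy|\geq cj$. Hence, for $x\in X_{O,B}$, the integral of $g(x,\cdot)$ over $y(x,\operatorname{int}B)$ is at least $[h_{O,B}(x)]$. As $(O,B)$ varies these sets are disjoint, because $\varphi$ is injective. Thus $h:=\sum h_{O,B}$ satisfies $[h]\leq G$, and
\[
\int h\de\Haus^m=[(1-\delta)c\eta^n]\sum_{O,B}\Haus^m(Z_{O,B})\geq\Bigl[\frac{(1-\delta)(1-2\delta)}{1+\delta}\,c\Bigr].
\]
Since $\delta$ is arbitrary, $\int G\geq[c]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarea}]
Neither side changes if we remove from $A$ a set of dimension less than $e$, or the critical points of $f$, whose image has dimension less than $m$. So we may assume that $A$ is a finite disjoint union of manifolds, on each of which some $e-m$ coordinates $w$ complete $f$ to a diffeomorphism $(f,w)$ onto an open subset of $K^e$. If $m=e$, apply Theorem~\ref{thm:measure}(3) to each piece and add.

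Otherwise, compose the maps $w$ with diffeomorphisms of $K^{e-m}$ onto disjoint boxes. Then $(f,w)$ is injective on $A$. Its inverse $\Psi$ satisfies $J_e\Psi\cdot(J_mf\circ\Psi)=J_{e-m}(\Psi(y,\cdot))$, by linear algebra. Now apply Theorem~\ref{thm:measure}(3) and Lemma~\ref{lem:fubini}.
\end{proof}

Let $\Gr\subseteq K^{n\times n}$ be the manifold of orthogonal projections of rank $e$, where $1\leq e\leq n$. Its dimension is $d:=e(n-e)$. Over the reals, the mean of $J_e(p|_T)$ for $p\in\Gr$, where $T$ is a fixed $e$-plane, is the Crofton constant~\cite{morgan}
\[
\beta:=\Gamma\bigl(\tfrac{e+1}2\bigr)\Gamma\bigl(\tfrac{n-e+1}2\bigr)\big/\bigl(\sqrt\pi\,\Gamma\bigl(\tfrac{n+1}2\bigr)\bigr).
\]

\begin{thm}[Cauchy-Crofton Formula]
Let $A\subseteq K^n$ and $g:A\to K_{\geq0}$ be definable, with $\dim A\leq e$. Then
\[
\int_\Gr\int_{p(K^n)}\sum_{x\in A\cap p^{-1}(y)}g(x)\de\Haus^e(y)\de\Haus^d(p)=[\beta]\,\Haus^d(\Gr)\int_Ag\de\Haus^e .
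\]
\end{thm}
\begin{proof}
By Theorem~\ref{thm:coarea}, the inner integral is $\int_Ag(x)J_e(p|_{T_xA})\de\Haus^e(x)$. Parametrize $A$ and $\Gr$, up to lower dimension, by open subsets of $K^e$ and $K^d$. Two applications of Lemma~\ref{lem:fubini} then exchange the order of integration. The integral $\int_\Gr J_e(p|_T)\de\Haus^d(p)$ does not depend on $T$, by orthogonal invariance. For $T=K^e\times\{0\}$ the data are bounded and semialgebraic without parameters. On such sets the measure of~\cite{fv} is the real one \cite[Theorem~7.1]{fv}, so by Theorem~\ref{thm:measure}(4) this integral equals $[\beta]\Haus^d(\Gr)$.
\end{proof}

\section{A paradoxical set}\label{sec:paradox}

\begin{thm}\label{thm:paradox}
There is a non-archimedean o-minimal field $R$ such that, for every $n\geq2$:
\begin{enumerate}
\item some definable $X\subseteq(0,1)^n$ with nonempty interior has a definable partition $X=X_1\sqcup X_2$ with $X_1\cong X\cong X_2$;
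\item for every infinitesimal $\epsilon>0$ in $R$, the box $(0,1+\epsilon)\times(0,1)^{n-1}$ is $\cong$ to a subset of $(0,1)^n$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:optimal}
For this $X$, no invariant measure satisfies~\eqref{eq:hpp}, in $R$ or in any elementary extension. Moreover, let $\mu$ be any monotone $\cong$-invariant map from the bounded definable subsets of $R^n$ to an ordered set. Then $\mu$ agrees on any two open boxes with the same measure $\Haus^n$.
\end{cor}
\begin{proof}
Part (1) gives $\mu(X)=2\mu(X)$. By (2) and linear changes of coordinates, each of the two boxes is $\cong$ to a subset of the other.
\end{proof}

For $n=1$, length is an exact invariant measure, so the range of $n$ is optimal. The rest of the paper proves Theorem~\ref{thm:paradox}.

\subsection{The field}
Let $\mathfrak M_0$ be the group of formal products $\prod_{q\in\Real}\ell_q^{r_q}$ with real exponents and well-ordered support. Such a product is $>1$ if its first nonzero exponent is positive. In the Hahn field $R_0:=\Real((\mathfrak M_0))$, put $\log\prod\ell_q^{r_q}:=\sum r_q\ell_{q+1}$. Let $R=\bigcup R_n$ be the usual exponential closure \cite[Ch.~5]{kuhlmann}. That is, $R_n=\Real((\mathfrak M_n))$, and $\log$ identifies $\mathfrak M_{n+1}\supseteq\mathfrak M_n$ with the purely infinite series of $R_n$.

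The field $R$ is real closed, each $R_n$ is closed under $\log$, and $\log:R_{>0}\to R$ is an isomorphism of ordered groups. It extends the real logarithm, it is given by its Taylor series infinitely near $1$, and $(\log z)/z$ is infinitesimal for infinite $z$. Its inverse is $\exp$, and $\log_j$, $\exp_j$ denote iterates.

A family in $R$ is \emph{summable} if it lies in some $R_n$ and is summable in that Hahn field. Products of summable families are summable. By Neumann's lemma~\cite{neumann}, so is the family of all monomials in a summable family of infinitesimals. We write $\lim u_j=u$ if $(u_{j+1}-u_j)_j$ is summable with sum $u-u_0$. Such limits respect sums and products.

Let $R_\infty$ be the set of positive infinite elements. Say that $y,z\in R_\infty$ have the same \emph{level}, $y\approx z$, if $\log_ky-\log_kz$ is finite for some $k$; it is then infinitesimal for all larger $k$. Levels are convex. We write $y\ll z$ if $y<z$ and $y\not\approx z$.

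Every level contains exactly one $\ell_q$. Indeed, if $z\in R_{n+1}$ then $\log z$ is at finite distance from $R_n$, and if $z\in R_0$ then $\log_2z$ is at finite distance from some $\ell_q$. In particular, the iterated logarithms of any element are coinitial in $R_\infty$. Put
\[
a:=\ell_0,\qquad s_0(y):=1,\qquad s_j(y):=1/(y\log y\cdots\log_{j-1}y).
\]

Consider the ring of all formal series in $S_1,S_2,\dots$ with coefficients in $\Real[Z]$. In it, define
\[
Q_0:=Z,\quad Q_{j+1}:=S_{j+1}^{-1}\log(1+S_{j+1}Q_j),\quad U:=\lim_jQ_j,\quad V:=\sum_{j\geq1}S_jQ_j .
\]
Here $Q_j$ involves only $Z,S_1,\dots,S_j$, and $Q_{j+1}-Q_j$ is divisible by $S_{j+1}Z^2$, so the limit exists coefficientwise. The series $U-Z$ is divisible by $Z^2$ and vanishes at $S=0$. By recursion on the degree in $S$, the series $U$ has a compositional inverse $\tilde U$ with the same two properties. A subscript $y$ means that $s_j(y)$ is substituted for~$S_j$.

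\begin{lem}\label{lem:summable}
For $y\in R_\infty$, the families $(\log_jy)_j$ and $(s_j(y))_j$ are summable. For finite $\epsilon$,
\begin{equation}\label{eq:logs}
\log_j(y+\epsilon)=\log_jy+s_j(y)Q_{j,y}(\epsilon).
\end{equation}
\end{lem}
\begin{proof}
The formula follows by induction on $j$. Since $s_j(\log y)=ys_{j+1}(y)$, the first assertion holds for $y$ if it holds for $\log y$. So we may assume $y=\ell_q+\epsilon$ with $\epsilon$ finite. For $\ell_q$ itself, both families are decreasing sequences of monomials. By~\eqref{eq:logs}, both $\log_jy-\log_j\ell_q$ and $s_j(y)$ are values at $(s(\ell_q),\epsilon)$ of series that are divisible by $S_j$ and involve no later variable. Each monomial in the $S_i$ therefore occurs for at most one $j$, and Neumann's lemma applies.
\end{proof}

\subsection{The form and the map}
For $y\in R_\infty$ define
\[
\gamma(y):=\exp\Bigl(-\sum_{j\geq1}\log_jy\Bigr).
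\]
For finite $\epsilon$ we have
\begin{equation}\label{eq:gamma}
y^{-2}<\gamma(y)<y^{-1},\qquad\gamma(\log y)=y\gamma(y),\qquad\gamma(y+\epsilon)=\gamma(y)e^{-V_y(\epsilon)}.
\end{equation}

\begin{lem}\label{lem:abel}
There is an increasing bijection $\Lambda$ from $R_\infty$ onto the finite elements of $R$, such that $\Lambda(e^y)=\Lambda(y)+1$, the levels are the fibres of $\st\Lambda$, and
\[
\Lambda(y+\epsilon)-\Lambda(y)=\gamma(y)U_y(\epsilon)\qquad\text{for finite }\epsilon.
\]
\end{lem}
\begin{proof}
For $y\approx z$ put
\[
d(y,z):=\lim_j\,(\log_jz-\log_jy)\,\gamma(\log_jy).
\]
Neither the existence nor the value of the limit changes if $y,z$ are replaced by their logarithms. If $z=y+\epsilon$ with $\epsilon$ finite, the $j$-th term is $\gamma(y)Q_{j,y}(\epsilon)$. So the limit always exists, and $d(y,y+\epsilon)=\gamma(y)U_y(\epsilon)$. Likewise $\lim\gamma(\log_jz)/\gamma(\log_jy)=1$, since for $z=y+\epsilon$ this quotient is a value of $\exp(-\sum_{i>j}S_iQ_i)$. It follows that $d(y,z)+d(z,w)=d(y,w)$.

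The map $U_y$ is a sign-preserving bijection of the finite elements. Hence $d(y,\cdot)$ is increasing, and its image consists of the finite multiples of the elements $\gamma(\log_ky)$. By~\eqref{eq:gamma} and coinitiality, these are exactly the infinitesimals. Now put $\Lambda(z):=-q+d(\ell_q,z)$ for $z\approx\ell_q$.
\end{proof}

\begin{dfn}
Fix an irrational $\theta\in(0,1)$. Define $\phi:R_\infty\to R_\infty$ by
\[
\Lambda(\phi(y)):=\st\Lambda(y)+\theta+2\bigl(\Lambda(y)-\st\Lambda(y)\bigr).
\]
\end{dfn}

\begin{lem}\label{lem:phi}
Let $y\in R_\infty$.
\begin{enumerate}
\item $\phi$ is an increasing bijection commuting with $\exp$, and $y<\phi(y)<e^y$.
\item If $i,j$ are integers with $i\theta+j>0$, then $\log_k\exp_j\phi^i(y)>\log_ky+1$ for all $k\geq0$.
\item If $w=\phi^{\pm1}(y)$ and $|\epsilon|\leq e^{-3y}$, then $\phi^{\pm1}(y+\epsilon)=w+\tilde U_w(\eta)$, where $\eta:=2^{\pm1}\gamma(y)U_y(\epsilon)/\gamma(w)$ and $|\eta|\leq4e^{-y}$.
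\item $\gamma(\phi(y))\phi'(y)=2\gamma(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1)--(3) follow from Lemma~\ref{lem:abel}. For the bound on $\eta$, use $\gamma(y)/\gamma(w)<w^2<e^{2y}$. Part (4) follows from (3), since $U$ and $\tilde U$ equal $Z$ modulo $Z^2$.
\end{proof}

From now on, $R$ is the ordered field with the constant $a$, the function $\exp$, and the restrictions of $\gamma$ and $\phi$ to $[a,+\infty)$, extended by $0$. The function $\Lambda$ is not part of the structure.

\begin{thm}\label{thm:omin}
The structure $R$ is o-minimal.
\end{thm}

The proof occupies \S\ref{sec:analytic} and \S\ref{sec:omin}.

\begin{proof}[Proof of Theorem~\ref{thm:paradox}]
Taking products with a cube, we may assume $n=2$. Let $b:=\log_ka$ for some $k$. The functional equations make $\gamma$ and $\phi$ definable on $[b,+\infty)$. On $[b,e^b)$ put $\psi(x):=\phi(x)$ if $\phi(x)<e^b$, and $\psi(x):=\log\phi(x)$ otherwise. The two branches have images $[\phi(b),e^b)$ and $[b,\phi(b))$, so $\psi$ is a bijection of $[b,e^b)$. By~\eqref{eq:gamma} and Lemma~\ref{lem:phi}, each branch satisfies $(\gamma\circ\psi)\psi'=2\gamma$. Let
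\[
X:=\{(x,y):b\leq x<e^b,\ 0<y<\gamma(x)\},
\]
let $X_1$ be the part where $y<\gamma(x)/2$, and let $X_2:=X\setminus X_1$. The map $(x,y)\mapsto(\psi(x),y/\psi'(x))$ shows that $X\cong X_1$. The map $(x,y)\mapsto(x,y+\gamma(x)/2)$ shows that $X_1\cong X_2$.

The set $X$ lies in $(0,e^b)\times(0,1)$ and contains $(b,b+1)\times(0,e^{-b})$. Divide the first coordinate by $e^b$. This proves (1), with a set $X$ that contains a box of area $e^{-2b}$. Given an infinitesimal $\epsilon>0$, choose $k$ so large that $e^{-2b}>\epsilon$. Send $X$ onto $X_1$, fix the rest of the unit square, and send $(1,1+\epsilon)\times(0,1)$ into $X_2$. This proves (2).
\end{proof}

\begin{rem}
The restriction of $\gamma$ to $[a,e^a]$ has no antiderivative $F$ in any o-minimal expansion of an elementary extension of $R$. Otherwise $\psi$ would show that $F(e^a)-F(a)$, which is positive, equals twice itself. So the Pfaffian closure theorem~\cite{speissegger} does not extend to arbitrary o-minimal fields.
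\end{rem}

\section{Analytic functions on an ultrapower}\label{sec:analytic}
Let $\mathfrak c:=2^{\aleph_0}$, and let $M=R^I/\mathcal U$ be a $\mathfrak c^+$-saturated ultrapower. In $M$ the words finite and infinitesimal, and the relations $\approx$ and $\ll$, refer to the standard integers. Put
\[
W:=\{z\in M:z\geq\log_ka\text{ for some }k\in\mathbb N\}.
\]
This is a union of levels. Its elements have representatives in $R_\infty^I$, so $\gamma$ and $\phi^{\pm1}$ are defined on $W$. By Lemma~\ref{lem:phi}(2), each orbit in $W$ of the group generated by $\exp$ and $\phi$ is linearly ordered by $\ll$.

If $z-y$ is finite, then $|\log_2z-\log_2y|$ is at most a finite multiple of $1/y$, hence at most $(\log y)^{-3}$. Therefore
\begin{equation}\label{eq:close}
y\approx z\quad\Longrightarrow\quad|\log_kz-\log_ky|\leq e^{-3\log_ky}\quad\text{for all large }k.
\end{equation}
By Lemma~\ref{lem:phi}(3), the maps $\phi^{\pm1}$ preserve $\approx$ on $W$. Being increasing, they also preserve~$\ll$.

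We shall handle isomorphisms through their graphs, so we work in the ring $M^2$, with $R$ embedded diagonally. Functions act coordinatewise. A relation such as $x<y$, $x\approx y$, $x\in W$ or ``$x$ is infinitesimal'' is required to hold in both coordinates. We write $x\sim y$ if $x/y-1$ is infinitesimal. An element $x$ is represented by a family $(x(\nu))_{\nu\in I\sqcup I}$, and ``almost all $\nu$'' refers to both copies of~$\mathcal U$.

\begin{dfn}
A \emph{scale} is a countable set $Y\subseteq W^2$ which contains $a$, is closed under $\exp$, $\log$ and $\phi^{\pm1}$, and is linearly ordered by $\ll$. It comes with representatives $y(\nu)\in R_\infty$ such that $(\log y)(\nu)=\log(y(\nu))$ for all $y\in Y$ and all~$\nu$.
\end{dfn}

Such representatives can be chosen one $\exp$-orbit at a time. Fix a scale $Y$, and let $\G$ be the group of finite products of rational powers of its elements. The logarithm of a nontrivial product is $\sim q\log y$, where $y$ is the largest element occurring and $q$ is its exponent. So $\G$ is linearly ordered, $Y$ is a basis of it over $\Q$, and each $\g\mapsto\g(\nu)$ is a homomorphism. Moreover, every $\g<1$ in $\G$ is less than some $1/\log_ka$. In particular, $\g(\nu)$ is then infinitesimal in $R$ for almost all~$\nu$.

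\begin{dfn}
The \emph{thread} of $y\in Y$ is the union of the two decreasing sequences $(s_j(y))_{j\geq1}$ and $((\log_jy)/y)_{j\geq1}$. A \emph{basic} set $T$ is a union of finitely many threads and a finite subset of $\G_{<1}$. Let $\langle T\rangle$ be the monoid it generates. A set is \emph{admissible} if it is contained in $\g\langle T\rangle$ for some $\g\in\G$ and some basic~$T$.
\end{dfn}

\begin{lem}\label{lem:admissible}
Admissible sets are closed under finite unions and products. Let $\Sigma$ be admissible. Then $\Sigma$ is reverse well-ordered, and $(\g(\nu))_{\g\in\Sigma}$ is summable for almost all $\nu$. If $\Sigma\subseteq\G_{<1}$, then $\Sigma\subseteq\langle T'\rangle$ for some basic~$T'$.
\end{lem}
\begin{proof}
Products are clear. If $\g'<\g$, then $\g\langle T\rangle\cup\g'\langle T\rangle\subseteq\g\langle T\cup\{\g'/\g\}\rangle$, which gives unions. The next two assertions follow from Neumann's lemma and Lemma~\ref{lem:summable}.

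For the last, let $\Sigma\subseteq\g\langle T\rangle$. Regard $T$ as an alphabet made of finitely many disjoint sequences and single letters. Let $t\sqsubseteq t'$ if $t'=t$ or $t'$ comes later in the same sequence. This is a well-quasi-order. By Higman's lemma~\cite{higman}, there are finitely many words $w_i$ with $\g w_i<1$, such that every word $w$ with $\g w<1$ has a subsequence dominating some $w_i$ letter by letter. Then $\g w$ is a product of $\g w_i$, of elements of $T$, and of quotients $t'/t$ with $t$ a letter of $w_i$ and $t\sqsubset t'$. If $t$ is the $j$-th term of a sequence of $y$, these quotients lie in the thread of $\log_jy$. So finitely many threads suffice.
\end{proof}

\begin{dfn}
Let $\B_n=\B_n(Y)$ be the ring of formal sums $f=\sum_\g f_\g\,\g$ with admissible support, where the $f_\g\in\Real[[X_1,\dots,X_n]]$ converge on a common open polydisc about $0$. Let $\B_n^\circ$ be the subring of sums supported in $\G_{\leq1}$. Call $f$ \emph{small} if $f\in\B_n^\circ$ and $f_1(0)=0$. A family of series, or of tuples of series, is \emph{bounded} if one admissible set and one polydisc serve for all its members.
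\end{dfn}

By Taylor expansion and Lemma~\ref{lem:admissible}, small series can be substituted into any series. In particular $\B_n^\circ$ is a local ring with residue field $\Real$, and its maximal ideal consists of the small series.

Let $u\in(M^2)^n$ be infinitesimal. For almost all $\nu$ we have $u(\nu)=r+\epsilon$, where $r$ is a real point of the polydisc of $f$ and $\epsilon$ is infinitesimal in $R$. Define $f(u)\in M^2$ by
\[
f(u)(\nu):=\sum_{\g,\alpha}\frac{\partial^\alpha f_\g(r)}{\alpha!}\,\epsilon^\alpha\,\g(\nu).
\]
Rearranging summable families shows that evaluation respects sums, products and substitution. Small series take infinitesimal values.

The next three lemmas are versions, with admissible supports, of the Weierstrass and strong Noetherian theorems of~\cite{clr}.

\begin{lem}[Weierstrass division]\label{lem:division}
Let $f\in\B_n^\circ$, and suppose that $f_1(0,X_n)$ has finite order $d$. Every $h\in\B_n^\circ$ can be written as $qf+r$, with $q\in\B_n^\circ$ and $r\in\B_{n-1}^\circ[X_n]$ of degree less than $d$. If $h$ ranges over a bounded family, so do $q$ and $r$. Moreover, $f$ is a unit of $\B_n^\circ$ times a monic polynomial in~$X_n$.
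\end{lem}
\begin{proof}
There are arbitrarily small polydiscs on which classical division by $f_1$ applies to all holomorphic functions, say $h=\mathsf q(h)f_1+\mathsf r(h)$. Extend $\mathsf q$ and $\mathsf r$ coefficientwise, and let $\tau(h):=(f_1-f)\mathsf q(h)$. The support of $f_1-f$ lies in $\langle T\rangle\setminus\{1\}$ for a basic $T$. So $h^*:=\sum_{i\geq0}\tau^i(h)$ exists, with support in $\operatorname{supp}(h)\langle T\rangle$, and $h=\mathsf q(h^*)f+\mathsf r(h^*)$. For the last assertion, divide $X_n^d$ by $f$. The coefficient $q_1$ is the classical quotient, so $q_1(0)\neq0$.
\end{proof}

\begin{lem}\label{lem:noether}
Every bounded family in $\B_n^k$ has finitely many members $h_i$ such that each member has the form $\sum q_ih_i$, with the $q_i$ in a fixed bounded subset of~$\B_n^\circ$.
\end{lem}
\begin{proof}
For fixed $n$, the case $k=1$ implies the others: apply it to the first coordinates, subtract to obtain a bounded family in $\B_n^{k-1}$, and repeat.

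For $k=1$ we use induction on $n$, and may assume that some member is nonzero. Choose a member $f$ with the largest leading monomial, and divide the family by that monomial. Now the family lies in $\B_n^\circ$, and $f_1\neq0$. If $n=0$, then $f$ is a unit. Otherwise, after a real linear change of variables, Lemma~\ref{lem:division} applies to $f$. The remainders form a bounded family in $\B_{n-1}^d$, to which the inductive hypothesis applies.
\end{proof}

\begin{lem}\label{lem:dominant}
Let $f\in\B_n$. Write $f=\sum_\lambda f^{[\lambda]}$ by grouping its terms either according to their degree in $X_n$, or according to the cosets of a $\Q$-subspace $\mathfrak H$ of $\G$. There are a finite set $F$ of indices and small series $g_\lambda$ such that
\[
f=\sum_{\lambda\in F}f^{[\lambda]}(1+g_\lambda).
\]
\end{lem}
\begin{proof}
In the second case, embed the countable group $\G/\mathfrak H$ in $(\Real,+)$, so that in both cases the indices are real. Multiplying each term by its index defines a derivation $\partial$ of $\B_n$. It maps $\B_n^\circ$ into its maximal ideal $\mathfrak p$.

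Let $\mathcal F$ be the set of sums $\sum c_\lambda f^{[\lambda]}$, with $c_\lambda\in\Real$, whose coefficients converge on a fixed polydisc for $f$. It is bounded and stable under $\partial$. By Lemma~\ref{lem:noether}, the module $\mathcal N:=\B_n^\circ\mathcal F$ is finitely generated. So $\mathcal N/\mathfrak p\mathcal N$ has finite dimension over $\Real$, and $p(\partial)\mathcal N\subseteq\mathfrak p\mathcal N$ for some nonzero real polynomial $p$. Let $F$ be the set of indices that are roots of $p$. For each member of $\mathcal F$,
\[
\sum_{\lambda\notin F}c_\lambda f^{[\lambda]}=p(\partial)\sum_{\lambda\notin F}\frac{c_\lambda}{p(\lambda)}f^{[\lambda]}\in\mathfrak p\mathcal N .
\]
The sum on the right does lie in $\mathcal F$: in the first case the numbers $1/p(\lambda)$ are bounded, and in the second each coefficient is only multiplied by a constant. By Nakayama's lemma, the $f^{[\lambda]}$ with $\lambda\in F$ generate $\mathcal N$. The displayed relation, with all $c_\lambda=1$, gives the result.
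\end{proof}

\section{O-minimality}\label{sec:omin}

\begin{dfn}
A \emph{frame} with scale $Y$ is a real closed subfield $E$ of the ring $M^2$, of cardinality at most $\mathfrak c$, such that $f(u)\in E$ for all $n\geq0$, all $f\in\B_n(Y)$ and all infinitesimal $u\in E^n$.

An element $x\in M^2$ is \emph{compatible} with $E$ if, for each $c\in E$, either $x<c$ or $x>c$. An element $m>0$ is \emph{free} over $E$ if, for each $b\in E_{>0}$, either $m/b$ or $b/m$ is infinitesimal.
\end{dfn}

A frame contains $\Real$ and $\G$. Its positive elements are squares of units, so it is the graph of an isomorphism between two ordered subfields of~$M$.

\begin{lem}\label{lem:criterion}
Let $Y$ be a scale, $N\ni0$ a set of infinitesimals of $M^2$, and $P=\pm P_{>0}$ a multiplicative group in $M^2$ with $P_{>0}$ divisible. Assume that $|N|,|P|\leq\mathfrak c$, and that for each $p\in P$ one of $p$, $1/p$ lies in $\Real+N$. Let $\mathcal I$ be the set of values of small series at tuples from $N$, and put
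\[
E':=\{0\}\cup P\cdot(1+\mathcal I).
\]
If $f(u)\in E'$ for every series $f$ and every tuple $u$ from $N$, then $E'$ is a frame.
\end{lem}
\begin{proof}
By substitution, $1+\mathcal I$ is a divisible group. If $p'/p\in\Real+N$ and $i,i'\in\mathcal I$, then $p(1+i)+p'(1+i')$ has the form $pf(u)$ with $u$ from $N$. So $E'$ is an ordered field. Its infinitesimals lie in $\mathcal I$, because those of $P$ lie in $N$. By substitution again, $E'$ is closed under all series.

The natural valuation of $E'$ has residue field $\Real$ and divisible value group. It is henselian, since a simple real root is an analytic function of the coefficients. Hence $E'$ is real closed.
\end{proof}

\begin{rem}\label{rem:dominant}
To check the last hypothesis, it suffices to write $f(u)$ as a finite sum $\sum p_\lambda(1+i_\lambda)$, with $i_\lambda\in\mathcal I$ and $p_\lambda\in P\cup\{0\}$, in which the quotient of any two nonzero terms is infinite or infinitesimal. One then factors out the largest term.
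\end{rem}

\begin{lem}\label{lem:extend}
Let $E$ be a frame with scale $Y$. In each of the following cases there is a frame $E'\supseteq E\cup P$ in which every nonzero element is $\sim$ to an element of~$P$.
\begin{enumerate}
\item An element $x$ is given such that, for each $c\in E$, there is $b\in E^\times$ with $x-c\sim b$. Here $P=E^\times$, the scale is $Y$, and $x\in E'$.
\item An element $m$ free over $E$ is given. Here $P=E^\times m^\Q$, and the scale is $Y$.
\item A scale $Y'$ extending $Y$ is given, such that every nontrivial product of rational powers of elements of $Y'\setminus Y$ is free over $E$. Here the scale is $Y'$, and $P=E^\times\G'$, where $\G'$ is the group of $Y'$.
\end{enumerate}
\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:criterion}. In (1) and (2), $v$ denotes a tuple of infinitesimals of~$E$.

(1) Let $N$ be the set of infinitesimals in $E+Ex$. Given finitely many of them, not all in $E$, choose one, $u=c+bx$, with $|b|$ largest. Each of the others is an infinitesimal of $E$ plus $u$ times a finite element of $E$. So a value of a series at these elements has the form $h(v,u)$. By Lemma~\ref{lem:dominant},
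\[
h(X,Z)=\sum_{k\in F}h_k(X)Z^k(1+g_k(X,Z)).
\]
If all the elements $h_k(v)\in E$ vanish, the value is $0$. Otherwise let $b'$ be one of largest absolute value, and write $h_k(v)/b'=r_k+v'_k$, with $r_k$ real and $v'_k$ infinitesimal. Lemma~\ref{lem:division} applies to the series $\sum(r_k+X'_k)Z^k(1+g_k)$, whose order in $Z$ is the least $k$ with $r_k\neq0$. Therefore $h(v,u)\in p(x)(1+\mathcal I)$ for a nonzero polynomial $p$ over $E$.

Factor $p$ over $E$. A linear factor is $x-c=b(1+u')$, with $b\in E^\times$ and $u'\in N$. A quadratic factor is
\[
(x-c)^2+d^2=(b^2+d^2)\Bigl(1+\frac{b^2}{b^2+d^2}\bigl(2u'+(u')^2\bigr)\Bigr).
\]
Both lie in $E^\times(1+\mathcal I)$.

(2) Let $N$ consist of $0$ and the infinitesimals in $P$. Finitely many of these can be written as $b_i\xi^{k_i}$, with $b_i\in E$, integers $k_i$, and $\xi$ a root of $m$. Let $u$ be the largest of the $|b_i|^{1/k_i}\xi$ with $k_i>0$, and $w$ the largest of the $|b_i|^{1/|k_i|}\xi^{-1}$ with $k_i<0$; take $0$ if there are none. Then $u$ and $w$ are infinitesimal, and $uw\in E$. Each $b_i\xi^{k_i}$ with $k_i\neq0$ is a positive power of $u$ or $w$ times a finite element of $E$. So a value of a series at these elements has the form
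\[
h(v,u,w)=h_+(v,uw,u)+w\,h_-(v,uw,w).
\]
Here $h_+$ collects the monomials $u^iw^j$ with $i\geq j$, and $h_-$ collects the others; their coefficients converge on a smaller polydisc. Apply Lemma~\ref{lem:dominant} to the last variable of $h_+$ and of $h_-$. We get a finite sum $\sum c_k\xi^k(1+i_k)$, with $c_k\in E$ and distinct integers $k$, and Remark~\ref{rem:dominant} applies.

(3) Enumerate $Y'\setminus Y$ as $y_1,y_2,\dots$, and adjoin these elements one at a time by (2). This gives frames $E_k$ with scale $Y$, whose nonzero elements are $\sim$ to elements of $E^\times y_1^\Q\cdots y_k^\Q$. In particular, nontrivial products of the later $y_i$ are free over $E_k$. Let $E_\infty:=\bigcup E_k$. We apply Lemma~\ref{lem:criterion} to the scale $Y'$, the group $E_\infty^\times$, and the infinitesimals of $E_\infty$.

Let $f\in\B_n(Y')$ be supported in $\g\langle T\rangle$, and let $u\in E_\infty^n$ be infinitesimal. Let $\mathfrak H$ be the span of $Y$ and $y_1,\dots,y_k$. Choose $k$ so large that $u\in E_k^n$, and that $\mathfrak H$ contains $\g$, the finite part of $T$, and the elements whose threads occur in $T$. Let $\pi:\G'\to\mathfrak H$ be the projection that sends $y_i$ to $1$ for $i>k$. Each new thread in $T$ has finite image under $\pi$, and this image lies below $1$. So $\pi(T)=T_0\cup\{\m_1,\dots,\m_r\}$, where $T_0$ is a finite union of threads of $Y$ and $\m_i\in\mathfrak H_{<1}$.

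Group the terms of $f$ by cosets of $\mathfrak H$. Then $f^{[\lambda]}=\mathfrak n_\lambda\tilde f_\lambda$, where the $\mathfrak n_\lambda\in\ker\pi$ are distinct and $\tilde f_\lambda$ is supported in $\g\langle\pi(T)\rangle$. We claim that $\tilde f_\lambda(u)\in E_k$. Choose $t=1/\log_ja$ with every $\m_i/t$ infinitesimal. For each monomial of $\tilde f_\lambda$, choose an expression $\g\,\mathfrak h\,\m^\alpha$ with $\mathfrak h\in\langle T_0\rangle$, and replace the monomial by $\mathfrak h\,t^{|\alpha|}Z^\alpha$. By Neumann's lemma, only finitely many pairs $(\mathfrak h,\alpha)$ give the same $\mathfrak ht^{|\alpha|}$. So we obtain a series $h\in\B_{n+r}(Y)$, and
\[
\tilde f_\lambda(u)=\g\,h(u,\m_1/t,\dots,\m_r/t)\in E_k .
\]
The quotients of distinct $\mathfrak n_\lambda$ are free over $E_k$. Lemma~\ref{lem:dominant} and Remark~\ref{rem:dominant} now complete the proof.
\end{proof}

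\begin{dfn}
A frame is \emph{good} if it is closed under $\log$, and each of its elements in $W$ has the level of an element of its scale. It is \emph{full} if it is good and closed under $\exp$.
\end{dfn}

\begin{rem}\label{rem:good}
The frame $E'$ of Lemma~\ref{lem:extend} is good provided that, for each $p\in P_{>0}$, the element $\log p$ lies in $E'$ and, if it lies in $W$, has the level of an element of the scale. Indeed, if $z\in E'$ and $z\sim p$, then $\log z-\log p$ is an infinitesimal of $E'$; and the scale is closed under $\exp$.
\end{rem}

\begin{lem}\label{lem:full}
Every good frame is contained in a full frame. Full frames exist, and each is the graph of an isomorphism between substructures of~$M$.
\end{lem}
\begin{proof}
Let $E$ be good, and let $c\in E$ with $e^c\notin E$. For $b\in E_{>0}$ the element $c-\log b$ is infinite, since $E$ contains the exponentials of its finite elements. So $e^c$ is free over $E$. Adjoining it gives a good frame, by Lemma~\ref{lem:extend}(2) and Remark~\ref{rem:good}. Iterating and taking unions, we reach a full frame.

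For existence, let $Y$ be the orbit of $a$ under $\exp$ and $\phi$. Apply Lemma~\ref{lem:criterion} to $P=\Real^\times\G$ and its infinitesimals. Each $f(u)$ is the value of an element of $\B_0$, and so is $0$ or a leading term times an element of $1+\mathcal I$. The resulting frame is good, as in Remark~\ref{rem:good}.

Finally, let $E$ be full and let $z\in E$ lie in $W$. We must show that $\gamma(z),\phi(z)\in E$. For $y\in Y$, the sum $\sum_{j\geq1}\log_jy$ belongs to $\B_0$, and $U_y,\tilde U_y,V_y$ belong to $\B_1$. By the choice of representatives, their values are computed at almost every $\nu$ as in \S\ref{sec:paradox}. In particular $\gamma(y)\in E$.

Now take $y\in Y$ with $y\approx z$. By the functional equations, we may replace $y$ and $z$ by their $k$-th logarithms. By~\eqref{eq:close} we may then assume $|z-y|\leq e^{-3y}$. Since $\phi(y)\in Y$, equation~\eqref{eq:gamma} and Lemma~\ref{lem:phi}(3) put $\gamma(z)$ and $\phi(z)$ in~$E$.
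\end{proof}

\begin{lem}\label{lem:forth}
If $E$ is full and $x$ is compatible with $E$, then some full frame contains $E$ and~$x$.
\end{lem}
\begin{proof}
Let $Y$ be the scale of $E$. Put $x_0:=x$, and suppose that $x_n$ is compatible with $E$. If $x_n$ satisfies the hypothesis of Lemma~\ref{lem:extend}(1), stop. Otherwise there is $c_n\in E$ such that $m_n:=|x_n-c_n|$ is not $\sim$ to any element of $E$. For $b\in E_{>0}$, the two coordinates of $m_n/b$ determine the same cut in $\Real$; hence $m_n$ is free over $E$. Put $x_{n+1}:=\log m_n$. It is compatible with $E$, because $E$ is closed under $\exp$.

A full frame containing $E$ and some $x_n$ or $m_n$ contains $x$. By Lemma~\ref{lem:full}, it is enough to find such a good frame.

\emph{Case I: the process stops.} Apply Lemma~\ref{lem:extend}(1) and Remark~\ref{rem:good}.

\emph{Case II: some $m=m_n$ lies in $W$ and does not have the level of an element of $Y$.} Let $y\in Y$. In each coordinate, $m\approx y$ holds if and only if $|\log_km-\log_ky|<1$ for some $k$, and this depends only on the cut of $m$ over $E$. So $m\ll y$ or $y\ll m$.

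Let $O$ be the orbit of $m$ under the group generated by $\exp$ and $\phi$. This group preserves $Y$ and $\ll$, and $O$ is linearly ordered by $\ll$. Hence $Y':=Y\cup O$ is a scale. Since $E$ is good, no element of $O$ has the level of an element of $E$. So for $c\in E$ and $w\in O$, the quotient $c/w$ is infinite or infinitesimal.

Let $b\in E_{>0}$, and let $\mathfrak n\neq1$ be a product of rational powers of elements of $O$. Then $\log(b\mathfrak n)$ is $\log b$ plus a nontrivial rational combination of elements of $O$. It is therefore infinite, and $\sim$ either to $\log b$ or to a rational multiple of an element of $O$. Thus $\mathfrak n$ is free over $E$, and Lemma~\ref{lem:extend}(3) and Remark~\ref{rem:good} apply.

\emph{Case III: neither of the above.} We have $\log(m_n/e^{c_{n+1}})=\pm m_{n+1}$, so $m_{n+1}$ is infinite. Since $m_{n+2}$ is free,
\[
\log m_{n+1}=|c_{n+2}\pm m_{n+2}|\geq m_{n+2}/2 .
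\]
Hence $m_{n+2}/m_{n+1}$ is infinitesimal. Consider a finite product $p=b\prod m_n^{q_n}$, with $b\in E_{>0}$ and rational $q_n$, not all zero. Then $\log p=c+\sum\pm q_nm_{n+1}$ for some $c\in E$. Let $n$ be least with $q_n\neq0$. As $m_{n+1}$ is infinite and free, $\log p$ is infinite, and is $\sim$ to $c$ or to $\pm q_nm_{n+1}$.

So all these products are free over $E$, and we can adjoin $m_0,m_1,\dots$ in turn by Lemma~\ref{lem:extend}(2). The union contains each $\log p$. Every $m_n$ in $W$ has the level of an element of $Y$, so the union is good, as in Remark~\ref{rem:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omin}]
Let $E$ be a full frame with projections $E_1,E_2\subseteq M$, and let $x\in M\setminus E_1$. By saturation, some $x'\in M$ realizes the corresponding cut over $E_2$. Then $(x,x')$ is compatible with $E$. By Lemmas~\ref{lem:full} and~\ref{lem:forth}, and by symmetry, the full frames form a nonempty back-and-forth system. Hence they are graphs of elementary maps.

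Two elements with the same cut over $E_1$ can be paired with the same $x'$, so they have the same type over $E_1$. By saturation and compactness, every subset of $M$ definable over $E_1$ is a finite union of points and intervals. Every finite set of parameters lies in some such $E_1$. So $M$ is o-minimal, and so is its elementary substructure~$R$.
\end{proof}

\end{document}
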